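\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ess}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\id}{\mathrm{id}}

\title[Measurable colourings of spheres and normed planes]{Every sphere of radius $r>1/\sqrt3$, $r\ne1/\sqrt2$, needs six measurable colours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\begin{abstract}
Let $\chi_m(S^2_r)$ be the least number of measurable sets, none containing two points at distance $1$, that cover the sphere of radius $r$ in $\R^3$. We prove that $\chi_m(S^2_r)\le5$ if and only if $r\le1/\sqrt3$ or $r=1/\sqrt2$. It follows that $\chi_m(S^2_r)=6$ for every $r\in(1/\sqrt3,\sqrt3/2]$ other than $1/\sqrt2$, which solves the measurable Hadwiger--Nelson problem on these spheres. We also prove that every strictly convex normed plane needs at least six measurable colours, although a typical one has chromatic number $4$. The proof turns a measurable colouring into a cover by closed sets, finds a point around which the colours wind, and shows that with five colours the unit circle about that point cannot be covered. It uses only the Lebesgue density theorem and classical plane topology.
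\end{abstract}

\maketitle

\section{Introduction}

Call a subset of a metric space $X$ \emph{independent} if no two of its points are at distance $1$. Let $\chi(X)$ be the least number of independent sets that cover $X$, and $\chi_m(X)$ the least number of measurable ones. The OpenAI preprint~\cite{OAI} reduced the Hadwiger--Nelson problem to a measurable problem and proved $\chi(\R^2)\ge6$. With the same reduction, Li and Su~\cite{LS} identified the infimum of the independence ratios of finite planar sets with the supremum $m_1$ of the densities of measurable independent sets. The equality $\chi=\chi_m$ is now known in higher-dimensional Euclidean spaces~\cite{Dav,KKV} and in the hyperbolic plane~\cite{Vor}. In each case the task that remains is to evaluate the measurable constant, and none of these constants is known.

The same problem has long been studied on the sphere $S^2_r\subset\R^3$ of radius $r>1/2$, with the Euclidean distance. Simmons~\cite{Sim} and Cherkashin and Voronov~\cite{CV} proved $\chi(S^2_r)\ge4$, with equality for $r=1/\sqrt2$ and for $r\le\frac12\sqrt{3-\sqrt3}=0.563\ldots$; see~\cite{CV2} for more on small spheres. Finite graphs give $\chi(S^2_r)\ge5$ for two particular radii~\cite{VND}. Malen~\cite{Mal}, adapting an argument of Falconer~\cite{Fal}, proved $\chi_m(S^2_r)\ge5$ for all but countably many $r>1/\sqrt3$. Explicit maps use five colours for $r\le1/\sqrt3$, six for $r\le\sqrt3/2$~\cite{Sim,Mal}, and seven for large $r$~\cite{Sir}. We determine exactly when five measurable colours suffice.

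\begin{theorem}\label{thm:main}
$\chi_m(S^2_r)\le5$ if and only if $r\le1/\sqrt3$ or $r=1/\sqrt2$.
\end{theorem}

\begin{corollary}\label{cor:six}
$\chi_m(S^2_r)=6$ whenever $1/\sqrt3<r\le\sqrt3/2$ and $r\ne1/\sqrt2$.
\end{corollary}

As far as we know, no exact value of $\chi$ or $\chi_m$ larger than $4$ had been established for a two-dimensional sphere, the Euclidean plane or the hyperbolic plane.

The argument makes no use of smoothness, so it also applies to normed planes. Chilakamarri~\cite{Chi} showed that every normed plane needs four colours and has a seven-colouring by tiles.

\begin{theorem}\label{thm:norm}
Every strictly convex normed plane $X$ has $\chi_m(X)\ge6$. Hence $\chi_m(X)\in\{6,7\}$.
\end{theorem}

Neither hypothesis can be omitted. If the unit ball is a parallelogram or a hexagon, four measurable colours suffice. A typical norm, in the sense of Baire category, is strictly convex and has $\chi=4$, by Alon, Buci\'c and Sauermann~\cite{ABS}. In particular no finite graph can prove Theorem~\ref{thm:norm}.

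Both theorems hold equally for colour classes with the Baire property. We do not prove Theorem~\ref{thm:main} for arbitrary colourings: the averaging in~\cite{OAI,LS} needs an amenable group, and $SO(3)$ is not amenable as a discrete group. Nor do we determine $m_1$ or $\chi(\R^2)$.

Say that a point $y$ \emph{cuts} a set $K$ if $K$ has a point at distance less than $1$ from $y$ and a point at distance more than $1$. Call a closed set $C$ \emph{admissible} if no point of $C$ cuts a connected subset of $C$. An admissible set may contain unit distances; a closed disc of diameter $1$ is an example. Our results follow from three statements: the known upper bounds (Section~\ref{sec:upper}); a measurable $k$-colouring yields a cover by $k$ admissible sets (Section~\ref{sec:closed}); and five admissible sets cannot cover (Section~\ref{sec:five}). The last two are the new parts. The third follows the outline of the geometric half of~\cite{OAI}, with a different argument at each step (Remark~\ref{rem:OAI}).

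\section{Circles}\label{sec:circles}

Unit distance on $S^2_r$ corresponds to the angle $\theta$ with $2r\sin(\theta/2)=1$. The radii $1/\sqrt3$, $1/\sqrt2$, $\sqrt3/2$ give $\theta=2\pi/3$, $\pi/2$, $\arccos\frac13$. Except in Section~\ref{sec:upper}, $(M,d,\theta)$ is one of the following:
\begin{itemize}
\item the unit sphere with geodesic distance, where $0<\theta<2\pi/3$ and $\theta\ne\pi/2$;
\item $\R^2$ with a strictly convex norm, where $\theta=1$.
\end{itemize}
Independent sets, cutting and admissible sets now refer to the distance $\theta$. A \emph{motion} is a rotation of the sphere or a translation of the plane.

Write $S(x)=\{y:d(x,y)=\theta\}$. Its two \emph{sides} are the inside $\{d(x,\cdot)<\theta\}$ and the outside $\{d(x,\cdot)>\theta\}$. The closure of one side is a convex disc; it is the outside when $\theta>\pi/2$. Let $\sigma_x$ be normalized arc length on $S(x)$. The measure $d\sigma_x(y)\,dx$ is symmetric in $x$ and $y$. We use the following elementary facts.

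\begin{enumerate}[label=\textup{(G\arabic*)}]
\item\label{G1} Circles with different centres have at most two common points. Let $y\ne y'$ lie on $S(x)$. If they are not opposite points of $S(x)$, then $S(y)$ and $S(y')$ cross at $x$. If they are opposite, the closed convex discs bounded by $S(y)$ and $S(y')$ meet only in $x$.
\item\label{G2} For $y\in S(x)$, the circle $S(y)$ crosses $S(x)$ at two points $Ry$ and $R^{-1}y$. One can parametrize $S(x)$ by an angle so that opposite points differ by $\pi$ and $R$ is the rotation through an angle $\alpha$, where $0<\alpha<\pi$ and $\alpha\ne\pi/2$.
\item\label{G3} Fix $y$. On the torus of pairs $(z,u)$ with $z\in S(y)$ and $u\in S(z)$, the map $(z,u)\mapsto u$ is bi-Lipschitz near each pair for which $u$ is neither $y$ nor opposite to $y$ on $S(z)$.
\item\label{G4} For all but countably many $y\in S(x)$, the circle $S(y)$ has a tangent line at $x$. Two such lines coincide only for equal or opposite points $y$.
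\end{enumerate}

On the sphere, $\cos\alpha=\cos\theta/(1+\cos\theta)$, and the Jacobian in~\ref{G3} is a nonzero multiple of $\sin\angle yzu$. For a strictly convex norm, \ref{G1} and \ref{G4} are standard~\cite{MSW}. Taking $x=0$, we have $R^2y=Ry-y$ and $R^3y=-y$, which gives~\ref{G2} with $\alpha=\pi/3$. Finally, short arcs around two points of $S(0)$ that are neither equal nor opposite have disjoint closed sets of chord directions, which gives~\ref{G3}.

Let $\Delta(K)$ be the set of points that cut $K$. It is open. If $K$ is connected and $y\in\Delta(K)$, then $S(y)$ meets $K$. We shall often use the following observation.
\begin{equation}\label{eq:side}
\parbox{0.86\textwidth}{Let $x\in K$ and $y\in S(x)$. If $K$ has a point inside (outside) $S(y)$, then $\Delta(K)$ contains all points near $y$ that lie outside (inside) $S(x)$.}
\end{equation}

\section{The upper bounds}\label{sec:upper}

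\begin{proposition}[{\cite{Sim,Mal}}]\label{prop:upper}
The sphere has a Borel colouring avoiding the angle $\theta$ with four colours if $\theta=\pi/2$, with five if $\theta\ge2\pi/3$, and with six if $\theta\ge\beta:=\arccos\frac13$.
\end{proposition}

\begin{proof}
It suffices to colour the open faces of a finite map bounded by circular arcs. Indeed, let $g_t$ be the rotations about a generic axis, and give $x$ the colour that $g_tx$ has for all small $t>0$.

For $\theta=\pi/2$, give one colour to each pair of opposite octants. For $\theta\ge2\pi/3$, take the cap of radius $\pi/3$ about the north pole, and divide the rest by four equally spaced meridians. Two points of one of these four faces, with colatitudes $a$ and $b$, have inner product greater than $\cos a\cos b>-\frac12$.

A face of the regular spherical dodecahedron has diameter $\beta$. So for $\beta\le\theta\le\pi-\beta$ we can give one colour to each pair of opposite faces. A face of the spherical cube has diameter $\pi-\beta$, so for larger $\theta$ we can give one colour to each of its faces.
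\end{proof}

\section{From measurable sets to closed sets}\label{sec:closed}

\begin{proposition}\label{prop:closed}
Suppose $M$ is covered by $k$ independent sets that are all measurable, or all have the Baire property. Then $M$ is covered by $k$ admissible sets.
\end{proposition}

For a Borel set $A$ put $s_A(x)=\sigma_x(A\cap S(x))$.

\begin{lemma}\label{lem:average}
Let $A_1,\dots,A_j$ be Borel sets, each having density $1$ at each of its points, and let $h_0\ge0$ be continuous with compact support. Put $h=h_0s_{A_1}\cdots s_{A_j}$ and $F(y)=\int h\,d\sigma_y$. Then $F$ is continuous. If $h(x)>0$, then $F(y)>0$ for every $y\in S(x)$.
\end{lemma}

\begin{proof}
Fix $y$. By~\ref{G3}, the measure $\nu=\int\sigma_z\,d\sigma_y(z)$ is absolutely continuous. For a motion $g$ we have $s_A(gz)=s_{g^{-1}A}(z)$, and so
\[
 |F(gy)-F(y)|\le\|h_0\circ g-h_0\|_\infty+\|h_0\|_\infty\sum_{i\le j}\nu(g^{-1}A_i\,\triangle\,A_i).
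\]
The right side tends to $0$ as $g\to\id$.

Now let $h(x)>0$ and $y\in S(x)$. For each $i$ there is a point $u_i\in A_i\cap S(x)$ that is neither $y$ nor opposite to $y$. By~\ref{G3}, and because $u_i$ is a density point, the pairs $(z,u)$ within distance $\rho$ of $(x,u_i)$ with $u\notin A_i$ have measure $o(\rho^2)$. By Fubini's theorem, $\{z\in S(y):s_{A_i}(z)=0\}$ has arc-length density $0$ at $x$. This holds for every $i$, and $h_0>0$ near $x$. Hence $F(y)>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:closed}]
The closure of an open independent set $U$ is admissible. Indeed, no $x\in\overline U$ is at distance $\theta$ from a point $y\in U$, since a small motion would take both into $U$. So for connected $K\subset\overline U$ the open set $\Delta(K)$ misses $U$, and therefore misses $\overline U$. It is thus enough to find $k$ open independent sets $U_i$ with dense union.

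If the colour classes $A_i$ have the Baire property, let $U_i$ be the largest open set in which $A_i$ is comeagre. The union of the $U_i$ is dense. For $x,y\in U_i$, a generic small motion takes both points into $A_i$, so $U_i$ is independent.

In the measurable case take Borel representatives. We use only that the $A_i$ cover almost all of $M$ and that
\begin{equation}\label{eq:weak}
 \int_{A_i}s_{A_i}(x)\,dx=0\qquad(1\le i\le k).
\end{equation}
Let $B_1,B_2,\dots$ be a base of open discs of diameter less than $\theta$. For each $i$, go through this list, and add $B_n$ to $A_i$ whenever no point of $B_n$ is at distance $\theta$ from a point of the essential support of the current set $A_i$. Each step preserves~\eqref{eq:weak}, and so does the increasing union. Let $D_i$ be the essential support of the final set $A_i$, and put
\[
 U_i=\{x:S(x)\cap D_i=\emptyset\}.
\]
This set is open. Every $B_n\subset U_i$ was added at its turn, so $U_i\subset D_i$. Hence $U_i$ is independent.

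Suppose that some nonempty open set $V$ misses every $U_i$. Replace each $A_i$ by its set of density points. Take a nonzero continuous $h_0\ge0$ with compact support in $V$, and put $h_j=h_0s_{A_1}\cdots s_{A_j}$. By~\eqref{eq:weak}, $\int h_k=0$. Choose $j$ with $\int h_j>0=\int h_{j+1}$, and let $F(y)=\int h_j\,d\sigma_y$. By symmetry,
\[
 \int_{A_{j+1}}F(y)\,dy=\int h_{j+1}(x)\,dx=0 .
\]
Since $F$ is continuous, it vanishes on $D_{j+1}$. Now take $x$ with $h_j(x)>0$. Then $x\notin U_{j+1}$, so $S(x)$ contains a point $y\in D_{j+1}$. Lemma~\ref{lem:average} gives $F(y)>0$, a contradiction.
\end{proof}

\section{The lower bound}\label{sec:five}

\begin{theorem}\label{thm:closed}
$M$ cannot be covered by five admissible sets.
\end{theorem}

\subsection{Setting}
Suppose that admissible sets $C_1,\dots,C_5$ cover $M$. Write $\col(x)=\{i:x\in C_i\}$ for the set of \emph{colours} of $x$. Points near $x$ have no other colours. For a set $L$ of colours put $C_L=\bigcap_{i\in L}C_i$; we write $ij$ for $\{i,j\}$. Let $Z$ be the closed set of points with at least three colours. A \emph{continuum} is a compact connected set with more than one point.

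\begin{lemma}\label{lem:basic}
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $z$ lies on a continuum $K\subset C_L$, then $S(z)\subset\bigcup_{i\notin L}C_i$.
\item If an arc $I$ of $S(x)$ lies in $C_i$, then $R^{\pm1}y\notin C_i$ for every interior point $y$ of $I$. In particular $I$ has angular length at most $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $z'\in K\setminus\{z\}$. By~\eqref{eq:side}, each point of $S(z)\setminus S(z')$ is in the closure of $\Delta(K)$. By~\ref{G1}, all of $S(z)$ is in this closure. No point of $\Delta(K)$ has a colour from $L$, and $\bigcup_{i\notin L}C_i$ is closed.

(ii) The points $R^{\pm1}y$ cut $I$, by~\ref{G2}.
\end{proof}

We use three classical facts~\cite{HW,Why}.
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item\label{T1} Every point of a continuum lies in arbitrarily small subcontinua. A locally compact set containing no continuum is totally disconnected.
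\item\label{T2} Let $O\subset M$ be open and connected, and let $Y$ be a finite union of relatively closed, totally disconnected subsets of $O$. Then $O\setminus Y$ is dense in $O$ and connected. Consequently paths in $O$ can be moved off $Y$ by arbitrarily small perturbations.
\item\label{T3} (Zoretti) If $\{x\}$ is a component of a compact set, then arbitrarily small Jordan curves around $x$ avoid that set.
\end{enumerate}

\subsection{Two-coloured circles}
Call $x$ \emph{binary} if $S(x)\subset C_a\cup C_b$ for some colours $a,b$.

\begin{lemma}\label{lem:binary}
Let $S(x)\subset C_a\cup C_b$. There are points $P_k=R^kP_0$ of $S(x)\cap C_{ab}$, with $P_0,\dots,P_3$ distinct, having the following property. For each $k$ there are a side $H^-$ of $S(P_{k-1})$ and a side $H^+$ of $S(P_{k+1})$ such that, in a small neighbourhood of $P_k$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item one of the colours $a,b$ does not occur in $H^-\cup H^+$;
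\item the circle $S(x)$ passes at $P_k$ from $H^-\cap H^+$ to the complement of $\overline{H^-}\cup\overline{H^+}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Baire's theorem one of the two sets, say $C_a$, contains an arc of $S(x)$. Let $I$ be a maximal such arc. Its endpoints are limits of points of $S(x)\setminus C_a$, so they lie in $C_b$. By Lemma~\ref{lem:basic}(ii), the interior of $RI$ misses $C_a$, so $RI\subset C_b$. By the same lemma $RI$ is a maximal arc in $C_b$, since otherwise an endpoint of $I$ would not lie in $C_b$. The same applies to $R^{-1}$. Thus the arcs $R^kI$ are maximal alternately in $C_a$ and in $C_b$, and the interior of each misses the other set. In particular $R^3\ne\id$, and $R^2\ne\id$ by~\ref{G2}. Let $P_0$ be an endpoint of $I$.

Let $H^\pm$ be the side of $S(P_{k\pm1})$ that the arc $R^kI$ enters from $P_k$. Then (ii) follows from~\ref{G2}. For (i), fix an interior point $m$ of $R^{k-1}I$ close to $P_{k-1}$. The sign of $d(y,m)-\theta$ is a nonzero constant for $y$ near $P_k$. If such a $y$ is interior to $R^kI$, then $S(y)$ crosses $S(x)$ exactly once between $P_{k-1}$ and $m$, so $d(y,P_{k-1})-\theta$ has the other sign. Hence every point of $H^-$ near $P_k$ cuts $R^{k-1}I$. In the same way every point of $H^+$ near $P_k$ cuts $R^{k+1}I$. These two arcs have the same colour.
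\end{proof}

\begin{lemma}\label{lem:discrete}
The set of binary points has no accumulation point, and $Z$ is totally disconnected.
\end{lemma}

\begin{proof}
For fixed $a,b$, the condition $S(x)\subset C_a\cup C_b$ is closed. Suppose it holds for $x$ and for a sufficiently close point $x'$. Apply Lemma~\ref{lem:binary} to $x$, and let $k\in\{0,1,2\}$. Near $P_k$, the circle $S(x')$ contains an arc that starts in $H^-\cap H^+$ and ends outside $H^-\cup H^+$. Let $y$ be its first point outside $H^-\cup H^+$. By (i), the closed subarc up to $y$ lies in one of $C_a,C_b$. It is therefore not cut by $P_{k\pm1}\in C_{ab}$, so it stays in $\overline{H^-}\cap\overline{H^+}$. Thus
\[
 y\in S(P_{k-1})\cap S(P_{k+1})=\{x,P_k\},
\]
and $y=P_k$. So $S(x')$ contains $P_0,P_1,P_2$, and $x'=x$ by~\ref{G1}.

If $Z$ contained a continuum, then by Baire's theorem and~\ref{T1} so would some $C_L$ with $|L|=3$. All points of that continuum would be binary by Lemma~\ref{lem:basic}(i), which is impossible.
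\end{proof}

\subsection{Essential points}
We attach to each point $x$ two graphs on $\{1,\dots,5\}$. The pair $ij$ is an edge of $\Gamma(x)$ if every neighbourhood of $x$ contains a continuum lying in $C_{ij}$. It is an edge of $\Gamma_0(x)$ if some continuum in $C_{ij}$ contains $x$. Then $\Gamma_0(x)\subset\Gamma(x)$, and $\Gamma(x')\subset\Gamma(x)$ for $x'$ near $x$. Passing to the limit in Lemma~\ref{lem:basic}(i), we get
\begin{equation}\label{eq:edge}
 \col(y)\not\subset\{i,j\}\qquad\text{for all }y\in S(x)\text{ and all edges }ij\text{ of }\Gamma(x).
\end{equation}
If $\Gamma(x)$ contains the triangle $123$, then~\eqref{eq:edge} puts $S(x)\setminus Z$ inside $C_4\cup C_5$. As $S(x)\setminus Z$ is dense in $S(x)$,
\begin{equation}\label{eq:triangle}
 S(x)\subset C_4\cup C_5\qquad\text{if $\Gamma(x)$ contains the triangle $123$.}
\end{equation}

Fix $\theta'>\theta$, with $\theta'<2\pi/3$ on the sphere. By admissibility, every component of $C_i$ has diameter at most $\theta$. Being compact, it has a compact, relatively open neighbourhood in $C_i$ of diameter less than $\theta'$. So $C_i$ is a countable disjoint union of such sets, which we call \emph{pieces}. The family of all pieces of all five colours is locally finite, and a point outside $Z$ lies in at most two pieces.

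Let $\G$ be the complete graph whose vertices are the pieces. For $x\notin Z$ let $t(x)>0$ be the third smallest of the distances from $x$ to the pieces, capped at $1$. Give each piece $F$ the weight $\max(0,t(x)-d(x,F))$. At most two weights are positive, so normalizing them defines a continuous map
\[
 \varphi:M\setminus Z\longrightarrow\G .
\]
The pieces containing $x$ are exactly those of largest weight. In particular, $\varphi(x)$ is the midpoint of an edge $FF'$ if and only if $x\in F\cap F'$.

Call a loop in $M\setminus Z$ \emph{trivial} if its image in $\G$ is null-homotopic. Call $x$ \emph{essential} if every neighbourhood of $x$ contains a nontrivial loop. The essential points form a closed set $\Ess\subset Z$. We claim that
\begin{equation}\label{eq:homotopy}
 \text{loops in $M\setminus Z$ that are homotopic in $M\setminus\Ess$ have homotopic images in $\G$.}
\end{equation}
Indeed, let $D$ be a small disc about a point outside $\Ess$. Then $\varphi$ lifts on $D\setminus Z$ to the universal cover of $\G$. By~\ref{T2} the set $D\setminus Z$ is connected, so these lifts are permuted simply transitively by the deck group, and they restrict bijectively to the lifts on any smaller disc. They therefore form a covering space of $M\setminus\Ess$. Its monodromy along a loop in $M\setminus Z$ is the class of the image loop, and this proves~\eqref{eq:homotopy}.

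\begin{lemma}\label{lem:essential}
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Ess\ne\emptyset$.
\item If $x\in\Ess$, then $\Gamma(x)$ contains a cycle.
\item If $x$ is an isolated point of $\Ess$, then $\Gamma_0(x)$ contains a cycle.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) There is a loop in $M\setminus Z$, made of three paths, such that no set of diameter less than $\theta'$ meets all three. In the plane, perturb a large triangle using~\ref{T2}. On the sphere, perturb the equator divided into three equal arcs; a set meeting all three arcs has diameter at least $2\pi/3$. If $\Ess=\emptyset$, this loop is trivial by~\eqref{eq:homotopy}, so its image lifts to a loop in a tree. Three pairwise intersecting connected subsets of a tree have a common point. So the three paths contain points with the same value of $\varphi$. These points lie in one piece, a contradiction.

For (ii) and (iii), take a disc $D$ about $x$ that meets only pieces containing $x$. These pieces have different colours, and we name them by their colours. The image of a nontrivial loop in $D$ reduces to a closed walk without backtracking. Such a walk contains a cycle. It does not use the edge $ij$ if the loop avoids $C_{ij}$, since the image then misses the midpoint of that edge.

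(ii) If $D$ is small, $C_{ij}\cap D$ is totally disconnected for every non-edge $ij$ of $\Gamma(x)$. Move a nontrivial loop off all these sets by~\ref{T2}.

(iii) Take $D$ with $D\cap\Ess=\{x\}$. By~\eqref{eq:homotopy}, all Jordan curves around $x$ in $D\setminus Z$ give the same reduced closed walk $w$, up to direction, and $w$ is nontrivial because $x$ is essential. Let $ij$ be a non-edge of $\Gamma_0(x)$. The points outside $Z$ are dense in every continuum, by~\ref{T1}, so a continuum in $C_{ij}\cup Z$ lies in $C_{ij}$. Hence $\{x\}$ is a component of $(C_{ij}\cup Z)\cap\overline D$. By~\ref{T3}, some Jordan curve around $x$ in $D$ avoids $C_{ij}\cup Z$. So $w$ does not use $ij$.
\end{proof}

\subsection{Isolated essential points}

\begin{lemma}\label{lem:isolated}
Every accumulation point of $\Ess$ is binary. Consequently the isolated points of $\Ess$ are dense in $\Ess$.
\end{lemma}

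\begin{proof}
The second claim follows from the first and Lemma~\ref{lem:discrete}. For the first, let $x_n\in\Ess\setminus\{x\}$ tend to $x$, and suppose that $x$ is not binary. By~\eqref{eq:triangle}, $\Gamma(x)$ has no triangle. After passing to a subsequence and renaming colours, $\Gamma(x)$ and all the $\Gamma(x_n)$ contain the same cycle, either $1234$ or $12345$. We may also assume that, in a chart at $x$, the direction from $x$ to $x_n$ tends to a unit vector $\delta$. Choose motions $g_n\to\id$ with $g_nx=x_n$.

\emph{Labels.} For the $4$-cycle, the \emph{labels} are the sets $13$, $24$ and $\{5\}$. For the $5$-cycle they are the five diagonals. By~\eqref{eq:edge}, the sets $C_L$, with $L$ a label, cover $S(x)$ and every $S(x_n)$. If any one label is omitted, some two colours together meet all the remaining labels. Since $x$ is not binary, for each label $L$ there is thus a point $u_L\in S(x)$ lying in no $C_{L'}$ with $L'\ne L$. Near $u_L$, both $S(x)$ and $S(x_n)$ lie in $C_L$. By~\ref{G4} we can move the $u_L$ slightly so that the circles $S(u_L)$ have tangents at $x$ that are distinct and not parallel to $\delta$.

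\emph{Types.} Choose a disc $N$ about $x$ such that $C_{ij}\cap N$ is totally disconnected for each non-edge $ij$ of $\Gamma(x)$. Let $Y$ be the union of these sets. Let $h_L^+,h_L^-\subset N$ be the two short arcs of $S(u_L)$ starting at $x$, with $x$ removed. The sign records the side of the line $\R\delta$ into which the arc starts. By~\ref{G1}, every point of $h_L^\pm$ cuts an arc of $S(x)$ around $u_L$, and so has no colour from $L$. Likewise no point of $g_nh_L^\pm$ has a colour from $L$ when $n$ is large. Let $O_L^\pm$ be the component of the open set $N\setminus\bigcup_{i\in L}C_i$ that contains $h_L^\pm$. For large $n$ it meets, and hence contains, $g_nh_L^\pm$.

By~\ref{T2}, $O_L^\pm\setminus Y$ is connected. The colours of any one of its points form a clique in the graph $\Gamma(x)-L$. So the colours of all its points lie in a single component $\tau_L^\pm$ of this graph. By density, $O_L^\pm$ is covered by the sets $C_i$ with $i\in\tau_L^\pm$.

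\emph{Crossing.} Let $L\ne L'$, and magnify the chart about $x$ by the factor $1/|x_n-x|$. Then $h_L^+$ and $h_{L'}^+$ converge to two different rays from $0$, on the same side of $\R\delta$. Their images under $g_n$ converge to the parallel rays from $\delta$. One of the first two rays crosses the translate of the other. So for large $n$, either $h_L^+$ meets $g_nh_{L'}^+$, or $h_{L'}^+$ meets $g_nh_L^+$. Thus the open sets $O_L^+$ and $O_{L'}^+$ intersect, and they have a common point outside $Y$. The same holds for the other sign. Therefore
\[
 \tau_L^+\cap\tau_{L'}^+\ne\emptyset\quad\text{and}\quad\tau_L^-\cap\tau_{L'}^-\ne\emptyset\qquad\text{for all labels }L,L'.
\]
In particular, $5\in\tau_{13}^\pm\cap\tau_{24}^\pm$.

In the case of the $5$-cycle, $\Gamma(x)$ has no further edges, so $\tau_{13}^+=\{4,5\}$. By cyclic symmetry, $\tau_{35}^+=\{1,2\}$. These two sets are disjoint, a contradiction.

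In the case of the $4$-cycle, as there is no triangle, we may assume by symmetry that $5$ is adjacent to neither $2$ nor $4$. Then $\tau_{13}^\pm=\{5\}$, so the arc $h_{13}^-\cup\{x\}\cup h_{13}^+$ lies in $C_5$. It is cut by $u_{\{5\}}\in C_5$, again a contradiction.
\end{proof}

By Lemmas~\ref{lem:essential} and~\ref{lem:isolated}, some graph $\Gamma_0(x)$ contains a cycle. We now exclude the lengths $3$, $4$ and $5$, in this order. Each step is used in the next through the following statement.
\begin{equation}\label{eq:boot}
\parbox{0.86\textwidth}{If no graph $\Gamma_0(x)$ has a cycle of length at most $\ell$, then every essential point has more than $\ell$ colours.}
\end{equation}
For isolated points of $\Ess$ this is Lemma~\ref{lem:essential}(iii). It extends to their limits because the $C_i$ are closed.

Given a cycle in $\Gamma_0(x)$, choose for each of its edges $e$ a continuum $K_e\subset C_e$ containing $x$. Say that $e$ is \emph{centred at} $Q$ if $K_e\subset S(Q)$. By~\ref{G1}, each edge is centred at no more than one point.

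\subsection{Triangles}

\begin{lemma}\label{lem:three}
No graph $\Gamma_0(x)$ contains a triangle.
\end{lemma}

\begin{proof}
Suppose $\Gamma_0(x)$ contains $123$. By~\eqref{eq:triangle}, Lemma~\ref{lem:binary} applies with the colours $4,5$. Choose $P_k$ among $P_0,\dots,P_3$ at which none of the three edges is centred. Two of the three continua then have points on the same side of $S(P_k)$, and any two edges involve all of $1,2,3$. By~\eqref{eq:side}, on one side $W$ of $S(x)$ only the colours $4$ and $5$ occur near $P_k$.

Near $P_k$, join the two arcs of $S(x)\setminus\{P_k\}$ by a path through $W$, starting in $H^-\cap H^+$. Let $y\in W$ be the first point of the path outside $H^-\cap H^+$. It lies on one of the circles $S(P_{k\pm1})$, and not on both, since these meet only in $x$ and $P_k$. So $y\in H^-\cup H^+$. By Lemma~\ref{lem:binary}(i), a whole disc about $y$ lies in one of $C_4,C_5$. This disc is cut by $P_{k-1}$ or $P_{k+1}$, and both points lie in $C_{45}$. This contradicts admissibility.
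\end{proof}

By~\eqref{eq:boot}, every essential point has at least four colours.

\subsection{Longer cycles}
Suppose that $\Gamma_0(x)$ contains the cycle $1234$ or $12345$. For a vertex $i$ of the cycle, let $K_i\subset C_i$ be the union of the continua $K_e$ of the two edges at $i$. For a diagonal $L$ of the cycle put
\[
 A_L=\{y\in S(x):\col(y)=L\}.
\]
By~\eqref{eq:edge} these sets are open in $S(x)$, and they are disjoint. A \emph{corner} is a boundary point, relative to $S(x)$, of one of the closures $\overline{A_L}$.

A point $y\in A_{13}$ cuts neither $K_1$ nor $K_3$. These two sets cannot both have points on the same side of $S(y)$, because by~\eqref{eq:side} one side of $S(x)$ would then have no colour near $y$. Thus
\begin{equation}\label{eq:opposite}
 \text{for $y\in A_{13}$, the sets $K_1$ and $K_3$ lie in the closures of different sides of $S(y)$.}
\end{equation}
The same holds for the other diagonals.

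\begin{lemma}\label{lem:corner}
Every corner $Q$ is essential, and at least one edge of the cycle is centred at $Q$. If $Q$ has all the colours of the cycle, at least two edges are centred at $Q$.
\end{lemma}

\begin{proof}
We may assume that $Q$ is a boundary point of $\overline{A_{13}}$. Take $y_n\in A_{13}$ tending to $Q$. By~\eqref{eq:opposite} and symmetry, we may assume that $K_1$ lies in the closed inside and $K_3$ in the closed outside of every $S(y_n)$. The same then holds for $S(Q)$.

We claim that $K_1\not\subset S(Q)$. Otherwise its two continua are arcs of $S(Q)$ containing $x$. They share no subarc, since such a subarc would lie in $Z$. So $K_1$ contains a neighbourhood of $x$ in $S(Q)$. By~\ref{G1} it is then cut by $y_n$ for large $n$, which is false. Likewise $K_3\not\subset S(Q)$. By~\eqref{eq:side}, near $Q$ the colour $1$ does not occur outside $S(x)$, and the colour $3$ does not occur inside.

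Arbitrarily near $Q$ there are points $y\in A_{13}$ and $y'\in S(x)\setminus(\overline{A_{13}}\cup Z)$. Note that $y'\notin C_{13}$. By~\ref{T2}, there is a small loop avoiding $Z$ that runs from $y$ to $y'$ inside $S(x)$ and returns outside. It meets $C_{13}$ only at $y$, where it passes from colour $3$ to colour $1$. Its image in $\G$ therefore crosses the midpoint of an edge exactly once. So the loop is nontrivial, and $Q\in\Ess$.

The cycle consists of two paths from $1$ to $3$. Suppose that $Q$ has all the colours of one of them. Then $Q$ cuts none of the sets $K_i$ along this path. So the path has an edge $ij$ with $K_i$ in the closed inside and $K_j$ in the closed outside of $S(Q)$. This edge is centred at $Q$. Being essential, $Q$ lacks at most one colour, so this applies to at least one of the two paths. If $Q$ has all the colours of the cycle, it applies to both.
\end{proof}

So there are finitely many corners, and they divide $S(x)$ into arcs. Give an arc the label $L$ if it lies in $\overline{A_L}$. Any other arc lies in $C_5$, and is possible only for the $4$-cycle; this follows from~\eqref{eq:edge} and the density of $S(x)\setminus Z$. Give such an arc the label $\{5\}$. An arc with label $L$ lies in $C_L$, and consecutive arcs have different labels. By Lemma~\ref{lem:basic}(ii), each arc has length at most $\alpha<\pi$. Hence
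\begin{equation}\label{eq:three}
 \text{there are at least three corners.}
\end{equation}

\begin{lemma}\label{lem:four}
No graph $\Gamma_0(x)$ contains a $4$-cycle.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:corner} there are at most four corners. Let $Q$ be an endpoint of an arc labelled $\{5\}$. It has the colour $5$ and at least three other colours, so it has a colour from every label. By Lemma~\ref{lem:basic}(ii), neither of the points $R^{\pm1}Q$ is interior to an arc. So both are corners.

Suppose first that every corner is such an endpoint. Then every second arc is labelled $\{5\}$, so there are exactly four corners, and $R$ permutes them. This gives $R^4=\id$, contrary to~\ref{G2}.

Otherwise some corner separates an arc labelled $13$ from one labelled $24$. Two edges are centred at it, so there are exactly three corners, and the third arc is labelled $\{5\}$. Each endpoint of this third arc is sent by $R$ and $R^{-1}$ to the other two corners. So all three arcs have length $2\pi/3$. The sets $A_{13}$ and $A_{24}$ are open and dense in their arcs, and therefore contain opposite points $y\in A_{13}$ and $y'\in A_{24}$. By~\eqref{eq:opposite}, the closed convex disc bounded by $S(y)$ contains $K_i$ for some $i\in\{1,3\}$. The one bounded by $S(y')$ contains $K_j$ for some $j\in\{2,4\}$. Since $ij$ is an edge of the cycle, both discs contain the continuum $K_{ij}$. This contradicts~\ref{G1}.
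\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
By Lemmas~\ref{lem:essential} and~\ref{lem:isolated}, some $\Gamma_0(x)$ contains a cycle. By Lemmas~\ref{lem:three} and~\ref{lem:four} it has length $5$, and by~\eqref{eq:boot} every essential point has all five colours. By Lemma~\ref{lem:corner}, at least two of the five edges are centred at each corner. So there are at most two corners, contrary to~\eqref{eq:three}.
\end{proof}

Proposition~\ref{prop:closed} and Theorem~\ref{thm:closed} prove Theorem~\ref{thm:norm} and the lower bound in Theorem~\ref{thm:main}. Proposition~\ref{prop:upper} gives the rest of Theorem~\ref{thm:main}, and Corollary~\ref{cor:six}.

\begin{remark}\label{rem:OAI}
The planar proof in~\cite{OAI} also attaches a graph of colour transitions to each point, shows that the points with a cycle are isolated, extracts continua, and excludes the lengths $3$, $4$, $5$. It works with weak-$*$ limits and Fourier decay. Its exclusions rest on the angle $\pi/3$ and on a placement of the Moser spindle. Here Proposition~\ref{prop:closed} removes the need for the analysis, and the exclusions need only~\ref{G1} and~\ref{G2}. Since that proposition uses only~\eqref{eq:weak}, the Euclidean case of our argument, combined with the transfer theorem of~\cite{OAI}, gives another proof of $\chi(\R^2)\ge6$.
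\end{remark}

\section*{Acknowledgements}
The outline of Section~\ref{sec:five} is taken from~\cite{OAI}. The exclusion of a colour from $\Delta(K)$ appears there and, for maps, in Sokolov and Voronov~\cite{SV}. The study of the unit circle about a three-coloured vertex goes back to Woodall~\cite{Woo} and Townsend~\cite{Tow}, and the use of density points to Falconer~\cite{Fal}. The three paths in Lemma~\ref{lem:essential}(i) are the usual device for bounding Urysohn width. This paper was written by Claude (Anthropic), and its proofs have not been machine-checked.

\begin{thebibliography}{99}
\bibitem{ABS} N. Alon, M. Buci\'c and L. Sauermann, \emph{Unit and distinct distances in typical norms}, Geom. Funct. Anal. 35 (2025), 1--42.
\bibitem{CV} D. Cherkashin and V. Voronov, \emph{On the chromatic number of 2-dimensional spheres}, arXiv:2203.08666.
\bibitem{CV2} D. Cherkashin and V. Voronov, \emph{Exact chromatic numbers of small spheres}, arXiv:2611.38307.
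\bibitem{Chi} K. B. Chilakamarri, \emph{Unit-distance graphs in Minkowski metric spaces}, Geom. Dedicata 37 (1991).
\bibitem{Dav} J. Davies, \emph{Measurable obstructions for unmeasurable colourings}, arXiv:2610.12301.
\bibitem{Fal} K. J. Falconer, \emph{The realization of distances in measurable subsets covering $\R^n$}, J. Combin. Theory Ser. A 31 (1981).
\bibitem{HW} W. Hurewicz and H. Wallman, \emph{Dimension Theory}, Princeton University Press, 1941.
\bibitem{KKV} M. Koshelev, A. Kupavskii and V. Voronov, \emph{Ordinary and measurable colorings of Euclidean three-space}, arXiv:2610.18907.
\bibitem{LS} S. Li and Y. Su, \emph{Every $n$ points in the plane contain $(m_1+o(1))\,n$ points with no unit distance}, arXiv:2610.15424.
\bibitem{Mal} G. Malen, \emph{Measurable chromatic number of spheres}, arXiv:1412.2091.
\bibitem{MSW} H. Martini, K. J. Swanepoel and G. Wei\ss, \emph{The geometry of Minkowski spaces---a survey. Part I}, Expo. Math. 19 (2001).
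\bibitem{OAI} OpenAI, \emph{The Euclidean plane is not five-colorable}, preprint, 2026, \url{https://github.com/openai/math}.
\bibitem{Sim} G. J. Simmons, \emph{The chromatic number of the sphere}, J. Austral. Math. Soc. Ser. A 21 (1976).
\bibitem{Sir} T. Sirgedas, \emph{The surface of a sufficiently large sphere has chromatic number at most 7}, arXiv:2107.11900.
\bibitem{SV} G. Sokolov and V. Voronov, \emph{On the chromatic number of the plane for map-type colorings}, arXiv:2502.01958.
\bibitem{Tow} S. P. Townsend, \emph{Every 5-coloured map in the plane contains a monochrome unit}, J. Combin. Theory Ser. A 30 (1981).
\bibitem{Vor} V. Voronov, \emph{On the chromatic number of the hyperbolic plane}, arXiv:2612.23347.
\bibitem{VND} V. Voronov, A. Neopryatnaya and E. Dergachev, \emph{Constructing 5-chromatic unit distance graphs embedded in the Euclidean plane and two-dimensional spheres}, Discrete Math. 345 (2022).
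\bibitem{Why} G. T. Whyburn, \emph{Analytic Topology}, American Mathematical Society, 1942.
\bibitem{Woo} D. R. Woodall, \emph{Distances realized by sets covering the plane}, J. Combin. Theory Ser. A 14 (1973).
\end{thebibliography}

\end{document}
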